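\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}

\title[Attracted orbits with and without parabolic curves]{Attracted orbits of tangent to the identity germs with and without parabolic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In dimension one, every orbit attracted to a tangent to the identity fixed point enters a petal. We show that this half of the flower theorem fails in every dimension $d\ge2$: there are germs with an isolated fixed point and an attracted orbit that lies on no parabolic manifold. In the opposite direction, for any germ of order $k+1$ in any dimension, every orbit that converges as $o(n^{-1/2k})$ lies on a canonical parabolic curve. Finally, we show that this rate is optimal: for $d\ge5$, the conclusion fails for some orbits of size exactly $n^{-1/2k}$.
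\end{abstract}

\maketitle

\section*{Introduction}

This paper studies the orbits that converge to the fixed point of a tangent to the identity germ, and asks whether parabolic manifolds account for all of them.

Let $f:(\C^d,0)\to(\C^d,0)$ be holomorphic, with $df_0=\id$ and $f\neq\id$. Its \emph{order} $k+1\ge2$ is the order of vanishing of $f-\id$. We call an orbit $p_{n+1}=f(p_n)$ \emph{attracted} if $p_n\ne0$ and $p_n\to0$. For $d=1$, the flower theorem of Leau and Fatou \cite{Lea,Fat} makes two assertions about such orbits: attracting petals exist, and every attracted orbit ends up in one of them.

In several variables the role of petals is played by \emph{parabolic manifolds}, and most of the literature concerns the first assertion. \'Ecalle \cite{Eca} and Hakim \cite{Hak} construct parabolic curves along non-degenerate characteristic directions. Abate \cite{Aba} finds them at every isolated fixed point in dimension $2$, where L\'opez-Hernanz and Rosas \cite{LR1} treat arbitrary characteristic directions. Formal invariant curves also carry parabolic manifolds \cite{LRRS,LRSV}. Mongodi and Ruggiero \cite{MR} use this to find parabolic manifolds for germs of $\C^3$ to which Abate's birational method does not apply. We refer to \cite{LH} for a recent survey.

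The second assertion is what would turn these constructions into a description of the stable set. It has been proved for special orbits or special germs: for orbits tangent to a non-degenerate direction, under conditions on the directors (see \cite{AR}); for orbits asymptotic to a formal invariant curve \cite{LRRS,LRSV}; and for reduced germs fixing a divisor \cite{LR2,Mor}. It is immediate for time-one maps of vector fields, such as those studied in \cite{AT}. Attracted orbits need not have a tangent direction \cite{Riv,ABT,BT}, but the spiralling orbits found in these works fill parabolic domains. To our knowledge, the general case had not been decided in any dimension $d\ge2$.

\smallskip

We first show that the second assertion is false. Consider the germ of $(\C^2,0)$
\begin{equation}\label{eq:example}
f=\exp(X)\circ K,\qquad
X=\frac{-x^2\partial_x+y\big(y-(1+i\omega)x\big)\partial_y}{1+\kappa x},\qquad
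K(x,y)=\big(xe^{-by^4},y\big),
\end{equation}
where
\[
\omega=\frac{2\pi}{\log2},\qquad \kappa=\frac{i}{2\pi}\Big(1+\frac3{\log2}\Big),\qquad b=\frac{18i}{(2\pi)^5}.
\]

\begin{introthm}\label{thm:A}
The germ \eqref{eq:example} has an isolated fixed point, and an attracted orbit $(p_n)$ such that
\[
\sup_n|d(f^n)_{p_0}v|=\infty\qquad\text{for every }v\ne0 .
\]
In particular this orbit lies on no parabolic manifold. More generally, for all $d\ge2$ and $k\ge1$ there is a tangent to the identity germ of $(\C^d,0)$, of order $k+1$ and with an isolated fixed point, having an attracted orbit that converges tangentially to a direction and lies on no parabolic manifold.
\end{introthm}

These orbits are in fact \emph{solitary}: they meet no holomorphic disc on which the iterates converge to $0$. So the failure does not depend on the precise definition of a parabolic manifold.

The orbits of Theorem~\ref{thm:A} converge slowly. Every attracted orbit satisfies $|p_n|\ge cn^{-1/k}$, and $n^{-1/k}$ is the actual rate in dimension one and along non-degenerate directions. Our second result recovers the flower theorem up to the square root of this rate. It makes no assumption on the fixed set, on characteristic directions, or on the existence of a tangent.

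\begin{introthm}\label{thm:B}
Let $f$ be a tangent to the identity germ of $(\C^d,0)$ of order $k+1$. There is $\varepsilon>0$ such that every attracted orbit with
\[
\limsup_{n\to\infty}n^{1/2k}|p_n|<\varepsilon
\]
lies on a parabolic curve. This curve is the image of a holomorphic embedding $\phi$ of a simply connected domain of $\C$, with $\phi(t+1)=f(\phi(t))$, and $\phi(n)=p_n$ for $n\gg0$.
\end{introthm}

We prove a more general criterion, in terms of the growth of derivatives along the orbit (Theorem~\ref{thm:controlled}). The parametrization $\phi$ is canonical, which has two global consequences (Corollary~\ref{cor:global}). An automorphism is the time-one map of a flow on the set of points attracted as $o(n^{-1/2k})$, even when its infinitesimal generator diverges. Moreover, no wandering Fatou component is attracted at that rate.

The rate in Theorem~\ref{thm:B} cannot be improved.

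\begin{introthm}\label{thm:C}
For all $d\ge5$ and $k\ge1$ there is a tangent to the identity germ of $(\C^d,0)$, of order $k+1$ and with an isolated fixed point, having a solitary orbit with $|p_n|\asymp n^{-1/2k}$.
\end{introthm}

The exponent comes from a competition between two quantities. Near $p_n$, the formal flow of $f$ can be realized up to an error $\exp(-c|p_n|^{-k})$, while the dynamics can amplify errors by $\exp(C\sum_{j\le n}|p_j|^k)$. They balance when $|p_n|^k$ is of order $n^{-1/2}$.

\smallskip

The exponentially accurate interpolation of near-identity maps goes back to Neishtadt \cite{Nei}; see \cite{BL} for the related Gevrey estimates. We use Newton's interpolation of iterates, as do Gelfreich and Vieiro \cite{GV}, and combine it with a shadowing argument.

The quadratic part of \eqref{eq:example} is one of those studied by Astorg and Boc Thaler \cite{ABT}. The idea of following an orbit through a geometric sequence of returns, with a logarithmic correction, comes from their work, which builds on \cite{ABDPR}. In \cite{ABT}, and in its extension \cite{BT}, the normal derivative of $f$ along the invariant line $\{x=0\}$ equals $1$. Here it does not, and its exponentially small cumulative effect produces a repelling fixed point for the return map. Both of our examples rely on effects of this kind, familiar from the splitting of separatrices \cite{GS}, in a setting where they can be computed by residues.

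\smallskip

Section~\ref{sec:background} fixes the terminology and constructs approximate iterates. Section~\ref{sec:example} studies \eqref{eq:example} and proves Theorem~\ref{thm:A}. Section~\ref{sec:curves} proves Theorem~\ref{thm:B} and its consequences. Section~\ref{sec:critical} proves Theorem~\ref{thm:C} and ends with some remarks.

\section{Background}\label{sec:background}

Germs are represented by injective maps on a small ball. We write $B_R$ for the Euclidean ball of radius $R$ centered at $0$, and $D(a,r)$ for a disc in $\C$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Parabolic manifolds and solitary orbits}

\begin{defi}
A \emph{parabolic manifold} is a complex submanifold $\Delta$ of positive dimension, with $0\in\partial\Delta$ and $f(\Delta)\subset\Delta$, on which $f^n\to0$ locally uniformly. It is a \emph{parabolic curve} if $\dim\Delta=1$. An orbit \emph{lies on} $\Delta$ if $p_n\in\Delta$ for $n\gg0$.
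\end{defi}

\begin{defi}
An attracted orbit $(p_n)$ is \emph{solitary} if, for every $m$, every holomorphic germ $\psi:(\C,0)\to(\C^d,p_m)$ such that $f^n\circ\psi\to0$ uniformly near $0$ is constant.
\end{defi}

A solitary orbit lies on no parabolic manifold. By Montel's theorem, pointwise convergence could replace uniform convergence in these definitions, as long as the orbits stay in a bounded set.

\begin{lem}\label{lem:criterion}
If $d(f^n)_{p_0}v\to0$ only for $v=0$, then the attracted orbit $(p_n)$ is solitary.
\end{lem}
\begin{proof}
Since $f$ is a local biholomorphism, we may take $m=0$. If $\psi(s)=p_0+s^lv+O(s^{l+1})$, then $f^n\circ\psi(s)=p_n+s^l\,d(f^n)_{p_0}v+O(s^{l+1})$. Cauchy's estimates give $d(f^n)_{p_0}v\to0$, so $v=0$.
\end{proof}

\subsection{Ramifications and products}

\begin{lem}\label{lem:lift}
Let $f$ be tangent to the identity, with an isolated fixed point and a solitary orbit $(p_n)$.
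\begin{enumerate}
\item Suppose $f(z)=(z_iu_i(z))_{i}$ with $u_i(0)=1$. Given positive integers $k_i$, set $\pi(z)=(z_i^{k_i})_i$ and
$\tilde f(z)=\big(z_i\,u_i(\pi(z))^{1/k_i}\big)_i$.
Then $\tilde f$ is tangent to the identity, has an isolated fixed point, and has a solitary orbit $(\tilde p_n)$ with $\pi(\tilde p_n)=p_n$ for $n\gg0$.
\item The product of $f$ with $z\mapsto z+z^{k+1}$ has an isolated fixed point, and its orbit $(p_n,0)$ is solitary.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), the map $\pi$ is finite and $\pi\circ\tilde f=f\circ\pi$. Hence orbits lift, fixed points project to fixed points, and non-constant discs project to non-constant discs. For (2), the first projection of a disc as in the definition is constant. The second is constant by the proof of Lemma~\ref{lem:criterion}, because the multiplier at $0$ is $1$.
\end{proof}

\subsection{Approximate iterates}

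Let $f$ have order $k+1$. We set
\[
\Delta_j=\sum_{i=0}^j(-1)^{j-i}\binom ji f^i,\qquad \Phi^t_N=\sum_{j=0}^N\binom tj\Delta_j\quad(t\in\C).
\]
The operator $u\mapsto u\circ f-u$ raises the order of vanishing by at least $k$, so $\Delta_j$ vanishes to order at least $jk+1$. Thus $f^t=\sum_{j\ge0}\binom tj\Delta_j$ is a formal map whose coefficients are polynomials in $t$. It is the usual iterate for $t\in\mathbb N$, hence $f\circ f^t=f^t\circ f=f^{t+1}$ for all $t$. Moreover $\Phi_N^t-f^t$ vanishes to order at least $N+2$.

\begin{lem}\label{lem:newton}
There is $\delta=\delta(f)>0$ such that, if $1\le N\le N'\le2N$, $|t|\le3N$ and $N|z|^k\le\delta$, then:
\begin{enumerate}
\item $|\Phi^t_N(z)|\le2|z|$ and $\|(d\Phi_N^t)_z^{\pm1}\|\le2$;
\item the map $E=f\circ\Phi^t_N-\Phi^t_{N'}\circ f$ satisfies $|E(z)|+\|dE_z\|\le e^{-N}$;
\item $|\Phi_N^{t+1}(z)-\Phi^t_{N'}(f(z))|\le e^{-N}$.
\end{enumerate}
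\end{lem}
\begin{proof}
Since $|f(z)|\le|z|(1+C|z|^k)$, there is $\delta_0>0$ such that $j|z|^k\le\delta_0$ implies $|f^i(z)|\le2|z|$ for $i\le j$. On the ball of radius $r=(\delta_0/j)^{1/k}$ we then have $|\Delta_j|\le2^{j+1}r$, and Schwarz's lemma improves this to
\[
|\Delta_j(z)|\le2|z|\big(2j|z|^k/\delta_0\big)^j .
\]
For $|t|\le4N$ and $1\le j\le2N$ we have $|\binom tj|\le(6eN/j)^j$. Therefore
\[
\Big|\binom tj\Delta_j(z)\Big|\le2|z|\big(12eN|z|^k/\delta_0\big)^j .
\]
Define $R$ by $NR^k=\delta_1$, where $\delta_1$ is small and independent of $N$. On $B_{2R}$ we get $|f(z)|\le2|z|$, and $|\Phi^t_{N'}(z)-z|\le|z|/2$ for all $|t|\le4N$ and $N\le N'\le2N$. So, for $|t|\le3N$, the three maps
\[
\Phi^t_N-\id,\qquad E,\qquad \Phi_N^{t+1}-\Phi_{N'}^t\circ f
\]
are bounded by $6R$ on $B_R$. The first vanishes to order at least $2$, and the other two to order at least $N+1$.

If $|u|\le6R$ on $B_R$, with $R\le1$, and $u$ vanishes to order at least $m+1\geq 2$, then Cauchy's estimates and Schwarz's lemma give $|u(z)|+\|du_z\|\le18(2|z|/R)^m$ on $B_{R/2}$. This is at most $e^{-m}$ for $|z|\le R/100$. We conclude with $\delta=\delta_1/100^k$.
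\end{proof}

\section{The example}\label{sec:example}

In this section $f$ is the germ \eqref{eq:example}. The quadratic part of $f-\id$ is $(-x^2,y^2-(1+i\omega)xy)$. It vanishes only at the origin, so the fixed point is isolated.

\subsection{Flow coordinates}

For $T,P$ large in the right half-plane, set
\[
\lambda=\frac TP,\qquad w=\frac{T(1-\lambda^{i\omega})}{i\omega},\qquad (x,y)=\Big(\frac1T,\frac1w\Big).
\]
For fixed $P$ we have $dw/dT=-1+(1+i\omega)w/T$, hence $X=(1+\kappa/T)^{-1}\partial_T$. So $\Theta(T)=T+\kappa\log T$ is a time parameter along the leaves. We use
\[
\tau=\Theta(P)-\Theta(T),
\]
the time remaining before $y$ has a pole, and write $\Pi(\tau,P)$ for the point $(x,y)$. Where $w\ne0$, the map $\Pi$ is a local biholomorphism. The flow of $X$ is $(\tau,P)\mapsto(\tau-t,P)$. Since $2^{i\omega}=1$, replacing $P$ by $2P$ with $T$ fixed does not change the point:
\begin{equation}\label{eq:deck}
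\Pi(\tau,P)=\Pi(\tau+P+\kappa\log2,\,2P).
\end{equation}

Fix $\epsilon>0$ small and $R$ large, and set
\[
V_j=\big\{(\tau,P):\ |2^{-j}P-1|<\epsilon,\quad \dist\big(2^{-j}\tau,[-\tfrac12,\tfrac14]\big)<\epsilon,\quad |\tau|>R\big\}.
\]

\begin{lem}\label{lem:step}
For $j\gg0$ and $(\tau,P)\in V_j$ we have $|w|\asymp|\tau|$ and $w=\tau\big(1+O(2^{-j}|\tau|)\big)$. Moreover $f(\Pi(\tau,P))=\Pi(\tau',P')$, where $(\tau',P')$ is holomorphic in $(\tau,P)$ and
\[
\tau'=\tau-1+O(2^{-j}|\tau|^{-2}),\qquad \log(P'/P)=b\tau^{-4}+O(2^{-j}|\tau|^{-3}).
\]
\end{lem}
\begin{proof}
On $V_j$ we have $|T|\asymp2^j$, and $\lambda$ lies in a small neighborhood of $[3/4,3/2]$. There $1-\lambda^{i\omega}$ has non-vanishing derivative and vanishes only at $\lambda=1$, so $|\lambda-1|\asymp2^{-j}|w|$. From $\tau=T(\lambda^{-1}-1)-\kappa\log\lambda$ we get
\begin{equation}\label{eq:tauw}
\tau/w=h_1(\lambda)+x\,h_2(\lambda),
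\end{equation}
where $h_1,h_2$ are holomorphic and independent of $j$, $h_1$ has no zeros, and $h_1(1)=1$. This gives the estimates on $w$.

The map $K$ preserves $w$ and multiplies $T$ by $e^\beta$, where
\[
\beta=bw^{-4}=b\tau^{-4}+O(2^{-j}|\tau|^{-3}).
\]
It therefore multiplies $1-\lambda^{i\omega}=i\omega w/T$ by $e^{-\beta}$. This is realized by a change of $\lambda$ of size $O(|\beta||\lambda-1|)=O(2^{-j}|\tau|^{-3})$. The formula for $P'$ follows from $P=T/\lambda$. Since $x$ changes by $O(2^{-j}|\beta|)$, equation \eqref{eq:tauw} shows that $\tau$ changes by $O(2^{-j}|\tau|^{-2})$. Finally, $\exp(X)$ subtracts $1$ from $\tau$ and preserves $P$.
\end{proof}

\subsection{Return maps}

We follow orbits that pass the $j$-th pole near the time $2^j$, at a distance proportional to $j$. Set $m_j=3\cdot2^{j-2}$ and $\nu=3i/2\pi$. For $(\xi,\eta)\in\C^2$ define
\[
\theta=2^j+i\,\frac{j\log2}{2\pi}+\xi,\qquad \Psi_j(\xi,\eta)=\Pi(\theta-m_j,\ 2^j+\eta).
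\]

\begin{prop}\label{prop:return}
On any bounded open subset of $\C^2$ there are, for $j\gg0$, holomorphic maps $\cR_j$ such that $f^{m_{j+1}-m_j}\circ\Psi_j=\Psi_{j+1}\circ\cR_j$. They converge uniformly to
\[
\cR(\xi,\eta)=\big(\xi+\eta+\nu+\nu e^{2\pi i\xi},\ 2\eta+2\nu e^{2\pi i\xi}\big).
\]
For $m_j\le n\le m_{j+1}$, the points $(x_n,y_n)=f^{n-m_j}(\Psi_j(\xi,\eta))$ satisfy, uniformly in $(\xi,\eta)$,
\begin{equation}\label{eq:sizes}
|x_n|\asymp2^{-j},\qquad c2^{-j}\le|y_n|\le C/j,\qquad \frac1{y_{2^j}}=i\,\frac{j\log2}{2\pi}+\xi+o(1).
\end{equation}
\end{prop}
\begin{proof}
Since $\im\theta\asymp j$, we have $\sum_{n\in\mathbb Z}|\theta-n|^{-l}=O(j^{1-l})$ for $l\ge2$. Start from $(\tau_{m_j},P_{m_j})=(\theta-m_j,2^j+\eta)$. By Lemma~\ref{lem:step} and induction on $n\le m_{j+1}$, the coordinates $(\tau_n,P_n)$ stay in $V_j$ and satisfy
\[
\tau_n=\theta-n+O(2^{-j}/j),\qquad \log(P_n/P_{m_j})=O(j^{-3}).
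\]
This gives \eqref{eq:sizes}. Summing the second formula of Lemma~\ref{lem:step}, we get
\[
\log(P_{m_{j+1}}/P_{m_j})=b\sum_{n\in\mathbb Z}(\theta-n)^{-4}+O(2^{-j}j^{-2}),
\]
because the terms with $n\notin[m_j,m_{j+1})$ contribute $O(8^{-j})$. For $\im\theta>0$, differentiating the Fourier series of $\pi\cot\pi\theta$ gives the classical identity
\[
\sum_{n\in\mathbb Z}(\theta-n)^{-4}=\frac{(2\pi)^4}6\sum_{l\ge1}l^3e^{2\pi il\theta}.
\]
Here $e^{2\pi i\theta}=2^{-j}e^{2\pi i\xi}$ and $b(2\pi)^4/6=\nu$. Hence
\[
P_{m_{j+1}}=2^j+\eta'+O(j^{-2}),\qquad\text{with }\eta'=\eta+\nu e^{2\pi i\xi}.
\]
We now pass to the next pole by \eqref{eq:deck}. The new value of $\eta$ is $2\eta'+o(1)$, and the new value of $\theta$ is $\theta+2^j+\eta'+\kappa\log2+o(1)$. Since $\kappa\log2-i(\log2)/2\pi=\nu$, the new value of $\xi$ is $\xi+\eta'+\nu+o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

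The map $\cR$ fixes $o=(0,-2\nu)$. As $2\pi i\nu=-3$, its differential there is
\[
A=\begin{pmatrix}-2&1\\-6&2\end{pmatrix},\qquad A^2=-2\,\id .
\]
For the norm $\|v\|^2=|v|^2+|Av|^2/2$ we have $\|Av\|=\sqrt2\|v\|$. Fix a small $\epsilon'>0$. By Cauchy's estimates, there is a closed ball $B$ centered at $o$ on which $\|d\cR_j-A\|\le\epsilon'$ for all $j\gg0$.

For $j\ge J\gg0$ and any $o'\in B$, the map $u\mapsto u-A^{-1}(\cR_j(u)-o')$ is a contraction of $B$ into itself. Hence $\cR_j(B)\supset B$. By compactness there are points $o_j\in B$, for $j\ge J$, with $\cR_j(o_j)=o_{j+1}$. They define an orbit $p_n=(x_n,y_n)$ with $p_{m_j}=\Psi_j(o_j)$, which we index by $n\ge m_J$. By \eqref{eq:sizes} it is attracted, and
\begin{equation}\label{eq:rate2}
|x_n|\asymp1/n,\qquad c/n\le|y_n|\le C/\log n .
\end{equation}

Let $v\ne0$ be a tangent vector at $p_{m_J}$, and let $v_j=(v_j',v_j'')$ be its image at $p_{m_j}$, read in the coordinates $(\xi,\eta)$. Then $v_{j+1}=(d\cR_j)_{o_j}v_j$, so
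\[
\tfrac43\|v_j\|\le\|v_{j+1}\|\le2\|v_j\|,\qquad v_{j+1}'=-2v_j'+v_j''+O(\epsilon'\|v_j\|).
\]
It follows that $\max(|v_j'|,|v_{j+1}'|)\ge c\|v_j\|$. Thus $|v_j'|\ge c\|v_j\|$ for infinitely many $j$.

The last formula in \eqref{eq:sizes} holds uniformly near $B$, so it can be differentiated. The derivative of $1/y_{2^j}$ along $v$ is therefore $v_j'+o(\|v_j\|)$. For infinitely many $j$, the derivative of $y_{2^j}$ along $v$ then has modulus at least $cj^{-2}(4/3)^j$. This proves the first claim, and the orbit is solitary by Lemma~\ref{lem:criterion}.

Both $X$ and $K$ preserve the coordinate axes, so Lemma~\ref{lem:lift}(1) applies with exponents $(k,2k)$. The lifted germ has order $k+1$, since $u_1=1-x+\cdots$. By \eqref{eq:rate2}, the first coordinate of the lifted orbit has size $n^{-1/k}$, and the second has size at least $cn^{-1/2k}$. So this solitary orbit is tangent to $[0:1]$. Lemma~\ref{lem:lift}(2) gives the remaining dimensions. \qed

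\section{Parabolic curves through controlled orbits}\label{sec:curves}

Now $f$ is any tangent to the identity germ of order $k+1$, and $\delta$ is the constant of Lemma~\ref{lem:newton}.

\begin{defi}\label{def:gauge}
Let $(p_n)_{n\ge n_0}$ be an attracted orbit, and set $M_n=d(f^{n-n_0})_{p_{n_0}}$. A \emph{gauge} for it is a non-decreasing sequence $(S_n)$ such that, for $n\gg0$,
\[
S_n\ge\log n,\qquad S_{n+1}\le S_n+1,\qquad \|M_n^{\pm1}\|\le e^{S_n},\qquad S_n|p_n|^k\le\delta/25 .
\]
The orbit is \emph{controlled} if it admits a gauge.
\end{defi}

\begin{thm}\label{thm:controlled}
Every controlled orbit lies on a parabolic curve, parametrized as in Theorem~\ref{thm:B}.
\end{thm}

We fix a controlled orbit and a gauge. We set
\[
N_n=\lceil24S_n\rceil,\qquad q_n(t)=\Phi^t_{N_n}(p_n)\quad(|t|\le3N_n).
\]
For $n\gg0$, Lemma~\ref{lem:newton} applies with $N=N_n$, $N'=N_{n+1}$ and $z=p_n$.

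\subsection{Shadowing}

\begin{prop}\label{prop:shadow}
There are $n_1$ and holomorphic maps $g_n:D(0,3N_n)\to\C^d$, for $n\ge n_1$, such that
\[
f\circ g_n=g_{n+1},\qquad |g_n(t)-q_n(t)|\le2e^{-19S_n}.
\]
Moreover, let $t\in\C$, and let $(z_n)$ be an orbit with $|z_n-q_n(t)|\le e^{-8S_n}$ for $n\gg0$. Then $z_n=g_n(t)$ for $n\gg0$.
\end{prop}
\begin{proof}
Set $L_n(t)=(d\Phi^t_{N_n})_{p_n}M_n$. Omitting $t$, Lemma~\ref{lem:newton} gives
\[
\|L_n^{\pm1}\|\le2e^{S_n},\qquad |f(q_n)-q_{n+1}|\le e^{-24S_n},\qquad \|df_{q_n}L_n-L_{n+1}\|\le e^{-23S_n}.
\]
A sequence $q_n+L_nu_n$ is an orbit if and only if $u_{n+1}=u_n+F_n(u_n)$, where
\[
F_n(u)=L_{n+1}^{-1}\big(f(q_n+L_nu)-q_{n+1}\big)-u .
\]
The second derivatives of $f$ are bounded. So, for $|u|\le e^{-6S_n}$ and uniformly in $t$,
\[
|F_n(0)|\le Ce^{-23S_n},\qquad \|(dF_n)_u\|\le Ce^{S_n}\big(e^{2S_n}|u|+e^{-23S_n}\big)\le Ce^{-3S_n}\le Cn^{-3}.
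\]

Fix $m\ge n_1\gg0$ and $|t|<3N_m$. Consider the sequences $(u_n)_{n\ge m}$, with the norm $\sup_n e^{20S_n}|u_n|$. Since $S_n$ is non-decreasing and $\sum n^{-3}$ converges, the operator
\[
(u_n)_n\longmapsto\Big(-\sum_{l\ge n}F_l(u_l)\Big)_n
\]
is a contraction of the closed unit ball. Its fixed point depends holomorphically on $t$, and gives an orbit $g_n(t)=q_n+L_nu_n$ with the required estimate.

An orbit $(z_n)$ as in the statement corresponds to a solution $(u_n')$ with $|u'_n|\le e^{-6S_n}$ for $n\gg0$. Then
\[
(1-Cn^{-3})|u_n-u_n'|\le|u_{n+1}-u'_{n+1}|,
\]
and $u_n-u_n'\to0$. Hence $u_n=u_n'$ for $n\gg0$. In particular, as $f$ is injective, $g_n(t)$ does not depend on $m$.
\end{proof}

Since $q_n(0)=p_n$, uniqueness gives $g_n(0)=p_n$. By Lemma~\ref{lem:newton}(3), the orbit $n\mapsto g_{n+1}(t)$ is $e^{-8S_n}$-close to $q_n(t+1)$. So $g_{n+1}(t)=g_n(t+1)$ for $n\gg0$. Using again that $f$ is injective, the formula $\phi(t)=g_n(t-n)$ defines a holomorphic map on $\mathcal D=\bigcup_{n\ge n_1}D(n,3N_n)$. It satisfies
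\begin{equation}\label{eq:phi}
\phi(t+1)=f(\phi(t)),\qquad \phi(n)=p_n,\qquad \sup_{D(n,3N_n)}|\phi|\le2|p_n|+2e^{-19S_n}.
\end{equation}

\subsection{Rigidity}

Let $\chi$ be holomorphic on $D(0,2N)$, with $|\chi|\le1$, and vanishing at $0,1,\dots,N$. Comparison with a Blaschke product and Stirling's formula give, for $|s|\le1$ and $N\gg0$,
\begin{equation}\label{eq:blaschke}
|\chi(s)|\le\prod_{l=0}^N\frac{2N(l+1)}{4N^2-l}\le\frac{(N+1)!}{(2N-1)^{N+1}}\le e^{-N}.
\end{equation}

\begin{lem}\label{lem:rigid}
Let $\psi$ be holomorphic and uniformly bounded on the discs $D(n,2N_n)$, $n\gg0$, with $\psi(t+1)=f(\psi(t))$. Suppose that, for some $a\in\C$, we have $\psi(n)=\phi(n+a)$ for $n\gg0$. Then $\psi(t)=\phi(t+a)$ on these discs for $n\gg0$.
\end{lem}
\begin{proof}
By \eqref{eq:blaschke} we have $|\psi(n+s)-g_n(s+a)|\le Ce^{-24S_n}$ for $|s|\le1$. Proposition~\ref{prop:shadow} and the injectivity of $f$ give $\psi(n+s)=g_n(s+a)$. We conclude by analytic continuation.
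\end{proof}

\begin{prop}\label{prop:inj}
The map $\phi$ is an injective immersion.
\end{prop}
\begin{proof}
Suppose that $\phi(t_1)=\phi(t_2)$ and $\varpi=t_1-t_2\ne0$. Apply Lemma~\ref{lem:rigid} to $\psi(t)=\phi(t+t_2)$ and $a=t_1$. It shows that $\phi$ is $\varpi$-periodic on every horizontal half-strip, far enough to the right. On such a half-strip, $\phi\to0$ at infinity by \eqref{eq:phi}.

If $\varpi$ is real, this forces $p_n=0$. Otherwise $\phi$ descends to a half-cylinder in $\C/\varpi\mathbb Z$, that is, to a punctured disc, and it tends to $0$ at the puncture. Then $p_n\to0$ exponentially, which contradicts $|p_{n+1}|/|p_n|\to1$.

Suppose now that $\phi'(a)=0$. Then $\phi'(a+n)=0$ for all $n\ge0$, and \eqref{eq:blaschke} gives $|\phi'|\le Ce^{-24S_n}$ on $D(n+a,1)$. The orbit $n\mapsto\phi(n+a+1)$ is therefore $e^{-8S_n}$-close to $q_n(a)$. By Proposition~\ref{prop:shadow} it coincides with $\phi(n+a)$, which contradicts injectivity.
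\end{proof}

\subsection{Proofs of Theorems~\ref{thm:controlled} and~\ref{thm:B}}

The domain $\mathcal D_0=\{\re t>n_1,\ |\im t|<\log\re t\}$ is simply connected and invariant by $t\mapsto t+1$, and its closure lies in $\mathcal D$. The map $\phi$ does not vanish, since $\phi(t)=0$ would give $\phi(t+1)=\phi(t)$. It tends to $0$ at infinity in $\overline{\mathcal D_0}$. So $\phi:\overline{\mathcal D_0}\to\C^d\setminus\{0\}$ is proper and injective, and $\phi(\mathcal D_0)$ is an embedded parabolic curve. This proves Theorem~\ref{thm:controlled}.

For Theorem~\ref{thm:B}, choose $C_0$ with $\|df_z^{\pm1}\|\le\exp(C_0|z|^k)$ near $0$. If $|p_n|^k\le\varepsilon^kn^{-1/2}$ for $n\gg0$, then $\log\|M_n^{\pm1}\|\le2C_0\varepsilon^k\sqrt n+O(1)$. Hence $S_n=\sqrt n$ is a gauge as soon as $2C_0\varepsilon^k<1$ and $\varepsilon^k\le\delta/25$. \qed

\subsection{Flows and wandering domains}

\begin{cor}\label{cor:global}
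Let $f$ be an open holomorphic self-map of $\C^d$ or $\mathbb P^d$, tangent to the identity of order $k+1$ at a point $0$. Let $W$ be the set of points $p$ whose orbit is attracted to $0$ with $|f^n(p)|=o(n^{-1/2k})$.
\begin{enumerate}
\item If $f$ is an automorphism, then $\C$ acts freely on $W$, with time-one map $f$. Each orbit map $\C\to W$ is an injective holomorphic immersion, on which $f^n\to0$ locally uniformly.
\item No wandering Fatou component contains a non-empty open subset of $W$.
\end{enumerate}
\end{cor}
\begin{proof}
All points of $W$ share the gauge $S_n=\sqrt n$. Write $\phi_p$ for the map \eqref{eq:phi} associated to $p\in W$.

For (1), extend $\phi_p$ to $\C$ by $\phi_p(t)=f^{-n}(\phi_p(t+n))$. Its values lie in $W$ by \eqref{eq:phi}. Lemma~\ref{lem:rigid} gives $\phi_{\phi_p(a)}(t)=\phi_p(t+a)$, so $(t,p)\mapsto\phi_p(t)$ is an action. The rest follows from Proposition~\ref{prop:inj}.

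For (2), Baire's theorem gives a ball $V\subset W$ in the component, and an integer $n_0$, such that $|f^n|\le\frac\varepsilon2n^{-1/2k}$ on $V$ for all $n\ge n_0$. Choose a ball $V'\subset f^{n_0}(V)$, and index the orbit of $p\in V'$ so that $p_{n_0}=p$. The construction of Proposition~\ref{prop:shadow} is uniform on $V'$. Hence, for some $m$, the point $g_m(t)$ is a holomorphic function $g_m(t,p)$ of both variables.

By Lemma~\ref{lem:rigid}, each map $g_m(t,\cdot)$ is injective, hence open. So $\bigcup_{t\in[0,1]}g_m(t,V')$ is a connected open set on which $f^n\to0$ uniformly. It contains both $f^{m-n_0}(V')$ and $f^{m-n_0+1}(V')$, which therefore lie in the same Fatou component.
\end{proof}

\section{The critical rate}\label{sec:critical}

We now construct a germ of $(\C^5,0)$ of order $2$. Along a suitable orbit, two exponentially small contributions cancel exactly. Their derivatives do not cancel, and the dynamics amplifies them.

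\subsection{The germ}

We keep $\omega=2\pi/\log2$. From now on $\tau=\sqrt{t-1/4}$ and $\zeta=\tau^{i\omega}$. The variable $t$ ranges over a sector $\Sigma=\{\re t\ge n_0-1,\ |\im t|\le\epsilon\re t\}$, where $n_0$ is large and $\epsilon$ is so small that $|\zeta|^{\pm1}\le5/4$. Consider the odd functions
\[
Y(\zeta)=\frac{\zeta}{\sqrt{1-\zeta^2/2}}=\sum_mY_m\zeta^m,\qquad Q(\zeta)=\sum_m\frac{2Y_m}{1+im\omega}\zeta^m\qquad(|\zeta|<\sqrt2).
\]
Since $Y_m\ge0$, we have $\re Q(1)>0$, and we set $\gamma=8/Q(1)$. Define
\begin{equation}\label{eq:base}
x=\frac1\tau,\qquad y=xY(\zeta),\qquad z_\pm=-\frac{\dot F_\pm}{F_\pm},\quad\text{where } F_\pm=(\tau\mp i/2)^{i\omega}-1 ,
\end{equation}
and dots denote derivatives in $t$. Direct differentiation gives
\begin{equation}\label{eq:field}
\dot x=-\frac{x^3}2,\qquad \dot y=y\,\ell(x,y),\qquad
\dot z_\pm=z_\pm^2+\frac{x^2}2\Big(\frac{i\omega-1}{1\mp ix/2}-1\Big)z_\pm ,
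\end{equation}
with $\ell=\frac{i\omega-1}2x^2+\frac{i\omega}4y^2$. The function $G=\exp(\gamma\tau Q(\zeta))$ satisfies $\dot G=\gamma yG$.

The poles of $z_\pm$ are simple, with residue $-1$. They are located at $\tau=2^j\pm i/2$, that is, at
\[
t_j^\pm=4^j\pm i2^j .
\]
On $\Sigma$ we have
\[
|x|\asymp|y|\asymp|t|^{-1/2},\qquad |z_\pm|\asymp1/\dist\big(t,\{t_j^\pm\}_j\big),\qquad |G|^{\pm1}\le e^{C\sqrt{|t|}} .
\]
In particular $z_\pm=O(t^{-1/2})$ on the real axis.

At $t_j^\pm$ we have $2^jx=1\mp ix/2$, hence $\zeta=\zeta_\pm(x):=(1\mp ix/2)^{-i\omega}$. Therefore $Gy=r_ju_\pm(x)$ at that point, where $r_j=2^{-j}e^{8\cdot2^j}$ and
\[
u_\pm(x)=(1\mp ix/2)\,Y(\zeta_\pm(x))\,\exp\Big(\frac\gamma x\big[Q(\zeta_\pm(x))-(1\mp ix/2)Q(1)\big]\Big).
\]
The germs $u_\pm$ are holomorphic and non-vanishing at $x=0$, and do not depend on $j$. We set
\[
h=\frac{z_+}{u_+(x)}-\frac{z_-}{u_-(x)},\qquad H=Gyh .
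\]
As a function of $t$, $H$ is meromorphic on $\Sigma$, with simple poles and
\begin{equation}\label{eq:residues}
\Res_{t_j^\pm}H=\mp r_j .
\end{equation}

Let $X$ be the vector field on $(\C^5,0)$ given by \eqref{eq:field} together with
\[
\dot w=w\big(\ell(x,y)+\gamma(y-w)\big).
\]
Set $B=X(h)+(\ell+\gamma y)h$. This is a holomorphic germ in $(x,y,z_+,z_-)$ that vanishes at $0$, and $\dot H=GyB$. We define
\[
f=\exp(X)\circ K,\qquad K(x,y,z_+,z_-,w)=\Big(x,y,z_+,z_-,\frac w{1+Bw}\Big).
\]
This germ is tangent to the identity of order $2$, and preserves each coordinate hyperplane. It is triangular, and the fixed point equations give successively $x=0$, $y=0$, $z_\pm=0$ and $w=0$. So the fixed point is isolated.

The function $\varrho=y/w-1$ satisfies $\dot\varrho=-\gamma y\varrho$, so $G\varrho$ is constant along the flow. The map $K$ adds $yB$ to $\varrho$. Hence, on the orbits of $f$ lying over the solution \eqref{eq:base}, the quantity $\sigma_n=G(n)\varrho_n$ evolves by
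\begin{equation}\label{eq:sigma}
\sigma_{n+1}=\sigma_n+\dot H(n).
\end{equation}

\subsection{A summation formula}

Let $\Lambda(t)=\pi^2/\sin^2(\pi t)$. The following lemma is a form of the Abel--Plana formula.

\begin{lem}\label{lem:plana}
Let $U$ be meromorphic on $\Sigma$, with poles only at the points $t_j^\pm$. Assume that $|U|\le C|t|^m|G|$ at distance at least $1/2$ from these points. Then there are numbers $I_n=O(n^m|G(n)|)$ such that
\[
I_{n+1}-I_n=\dot U(n)+\rho_n(U)+O(e^{-\epsilon n}),
\]
where $\rho_n(U)=\sum_\pm\Res_{t_j^\pm}(U\Lambda)$ if $n=4^j$, and $\rho_n(U)=0$ otherwise.
\end{lem}
\begin{proof}
Set
\[
I_n=\frac\pi2\int_{-\epsilon n/2}^{\epsilon n/2}\frac{U(n-\frac12+is)}{\cosh^2(\pi s)}\,ds .
\]
The line of integration is at distance at least $1/2$ from the poles. Since $|\dot G/G|\le1$, we have $|G(n-\frac12+is)|\le e^{1+|s|}|G(n)|$, which gives the bound on $I_n$.

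Apply the residue theorem to $U\Lambda$ on the rectangle $|\re t-n|\le1/2$, $|\im t|\le\epsilon n/2$. The residue at $n$ is $\dot U(n)$. The vertical sides give $I_{n+1}-I_n$, up to two short segments near the corners. On these segments and on the horizontal sides, $|U\Lambda|\le Ce^{C\sqrt n-\pi\epsilon n}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

\emph{Step 1: the orbit.} The function $\Lambda$ takes the same value $\Lambda_j=-\pi^2/\sinh^2(\pi2^j)$ at $t_j^+$ and at $t_j^-$. By \eqref{eq:residues}, $\rho_n(H)=0$ for all $n$. Lemma~\ref{lem:plana} applies with $m=-1/2$, and gives $I_{n+1}-I_n=\dot H(n)+e_n$ with $e_n=O(e^{-\epsilon n})$.

Then $\sigma_n=I_n+\sum_{l\ge n}e_l$ solves \eqref{eq:sigma}, and $\varrho_n=\sigma_n/G(n)=O(n^{-1/2})$. Setting $w_n=y(n)/(1+\varrho_n)$, we obtain an orbit
\[
p_n=\big(x(n),y(n),z_+(n),z_-(n),w_n\big),\qquad |p_n|\asymp n^{-1/2}\qquad(n\ge n_0).
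\]

\emph{Step 2: nearby orbits.} We deform \eqref{eq:base} into a four-parameter family of solutions of \eqref{eq:field}. We replace $t$ by $t+\theta$, the argument $\zeta$ of $Y$ and $Q$ by $e^\alpha\zeta$, and $F_\pm$ by $(\tau\mp i/2)^{i\omega}-e^{\beta_\pm}$. The identities $\dot G=\gamma yG$ and \eqref{eq:sigma} remain valid, with the deformed $G$ and $H=Gyh$. Together with $\sigma_{n_0}$, these parameters form a system of local coordinates at $p_{n_0}$, because the Jacobian matrix is triangular with non-zero diagonal.

Let $v$ be a tangent vector at $p_{n_0}$. Write $\partial_v$ for the derivative along $v$, and denote the first four components of $v$ again by $\theta,\alpha,\beta_\pm$. We assume that $\partial_vp_n\to0$, and we prove that $v=0$.

We have $\partial_vz_\pm=\theta\dot z_\pm-\beta_\pm\dot F_\pm/F_\pm^2$. At $t=4^j$ we have $\dot z_\pm\to0$, $|\dot F_\pm|\asymp4^{-j}$ and $|F_\pm|\asymp2^{-j}$. Hence $\beta_\pm=0$. Differentiating \eqref{eq:sigma} now gives $\partial_v\sigma_{n+1}-\partial_v\sigma_n=\dot U(n)$, where
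\[
U=\theta\dot H+\alpha LH,\qquad L=\partial_\alpha\log(Gy)=\gamma\tau\zeta Q'(\zeta)+\frac1{1-\zeta^2/2}.
\]
The function $U$ satisfies the hypothesis of Lemma~\ref{lem:plana} with $m=0$.

\emph{Step 3: the obstruction.} Since $\partial_vp_n$ is bounded and $|w_n|\asymp|y(n)|\asymp n^{-1/2}$, the formula $\sigma_n=G(n)(y(n)/w_n-1)$ gives $\partial_v\sigma_n=O(\sqrt n\,|G(n)|)$.

At the times $l_j=2\cdot4^j$ we have $\zeta=-1+O(4^{-j})$. As $Q$ is odd, $G(l_j)=\exp(-8\sqrt{l_j}+o(1))$. So $\partial_v\sigma_{l_j}\to0$, and the numbers $I_{l_j}$ associated to $U$ also tend to $0$. Summing the identity of Lemma~\ref{lem:plana} over $l_{j-1}\le n<l_j$, we get
\begin{equation}\label{eq:vanish}
\rho_{4^j}(U)\to0 .
\end{equation}

On the other hand, $\Res(\dot H\Lambda)=-\Res(H\dot\Lambda)$, and $\dot\Lambda(t_j^\pm)=\pm2\pi i\coth(\pi2^j)\Lambda_j$. By \eqref{eq:residues},
\[
\rho_{4^j}(U)=r_j\Lambda_j\Big[4\pi i\,\theta\coth(\pi2^j)-\alpha\big(L(t_j^+)-L(t_j^-)\big)\Big].
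\]
We have $|r_j\Lambda_j|\ge2^{-j}e^{(8-2\pi)2^j}$ and $8>2\pi$. So \eqref{eq:vanish} implies that the bracket is $O(4^{-j})$.

As a function of $\tau$, $L$ has third derivative $O(\tau^{-2})$. Hence
\[
L(t_j^+)-L(t_j^-)=i\,\frac{dL}{d\tau}(2^j)+O(4^{-j})=L_0-4\omega\,2^{-j}+O(4^{-j}),
\]
where the constant $L_0$ comes from the first term of $L$, and the term in $2^{-j}$ from the second. The bracket is thus
\[
(4\pi i\,\theta-\alpha L_0)+4\omega\alpha\,2^{-j}+O(4^{-j}).
\]
It follows that $\alpha=0$, and then that $\theta=0$. Now $\partial_v\sigma_n$ is constant, and it tends to $0$ along $(l_j)$. So $v=0$.

By Lemma~\ref{lem:criterion} the orbit is solitary, which proves the theorem for $d=5$ and $k=1$. Lemma~\ref{lem:lift}(1), with all exponents equal to $k$, gives a germ of order $k+1$ and a solitary orbit of size $n^{-1/2k}$. Lemma~\ref{lem:lift}(2) gives the dimensions $d>5$. \qed

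\subsection{Further remarks}

\subsubsection{Optimality of Theorem~\ref{thm:controlled} in dimension two}
Consider the orbit of \eqref{eq:example} found in Section~\ref{sec:example}. For $m_j\le n\le m_{j+1}$, the point $p_n$ is a bounded holomorphic function of $(\xi,\eta)$ near $o_j$. Since $\|d\cR_j\|\le2$, we get $\|M_n\|=O(n)$.

The vector field in \eqref{eq:example} preserves the form $(1+\kappa x)\,dx\wedge dy/\big(xy(y-i\omega x)\big)$. Along the orbit we have $|y-i\omega x|\asymp|y|$, the map $K$ multiplies this form by $1+O(|y_n|^4)$, and $\sum|y_n|^4<\infty$. Hence $|\det M_n|\asymp|x_ny_n^2|\ge cn^{-3}$.

By \eqref{eq:rate2}, the sequence $S_n=C\log n$ therefore satisfies all the conditions of Definition~\ref{def:gauge}, except that $S_n|p_n|$ is only bounded. So smallness cannot be weakened to boundedness in that definition, already for $d=2$.

\subsubsection{Low dimensions}
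For $2\le d\le4$, Theorems~\ref{thm:A} and~\ref{thm:B} both apply, but we do not know whether the exponent $1/2k$ is optimal. We also leave open whether a generic germ has solitary orbits.

\end{document}
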